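# A multi-step Richardson-Romberg extrapolation method for zero-free partition functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barvinok's interpolation method approximates a partition function in a zero-free region in quasi-polynomial time. Its polynomial-time versions essentially require bounded degree. We show that a Richardson-Romberg combination of Monte Carlo estimates, taken on a short real interval, achieves polynomial time throughout the zero-free region. Our main application is a classical fully polynomial randomized approximation scheme for the quantum Heisenberg and XXZ ferromagnets on arbitrary graphs, at any fixed fugacity off the unit circle. It rests on a new spectral gap estimate at small fugacity. We also obtain such schemes for complex permanents and hafnians and, on all graphs, for the matching polynomial and the ferromagnetic Ising model with complex fields.

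## 1. Statement of the Problem

Let $Z(z)$ be a polynomial whose coefficients are sums of exponentially many terms attached to an instance of size $n$. Suppose that $Z$ has no zero in a fixed complex domain $U$. Can $Z(z)$ be approximated in polynomial time for $z\in U$?

More precisely, we look for a *fully polynomial randomized approximation scheme* (FPRAS). Given the instance, a point $z\in\mathbb Q[i]$ and $\varepsilon\in(0,1)$, it must output $\hat Z\in\mathbb Q[i]$ with
$$\mathbb P\big(|\hat Z-Z(z)|\le\varepsilon|Z(z)|\big)\ge 3/4,$$
in time polynomial in the input size and $1/\varepsilon$.

Barvinok's method [Bar16] recovers $\log Z(z)$ from $O(\log(n/\varepsilon))$ Taylor coefficients at a point where the model is trivial. Computing them by enumeration takes time $n^{O(\log(n/\varepsilon))}$. Patel and Regts [PR17] made this polynomial on graphs of bounded degree. For dense matrices and general graphs, the quasi-polynomial bound has remained the main limitation of the method. Zero-freeness under all pinnings can also imply rapid mixing [CLV21], but a Markov chain needs positive weights.

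We approach the question through the idea of Frikha and Huang [FH14], which builds on [Pag07]. Their target cannot be simulated. They therefore run a stochastic algorithm at $R$ accessible values of a parameter and combine the outputs with weights solving a Vandermonde system. We do the same for $f=\log Z$. We estimate $f$ at real points $t_1,\dots,t_R$ where simulation is possible, and return $\sum_r w_r\hat f_r$. There are two errors.

- The *extrapolation error* is $f(z)-\sum_r w_rf(t_r)$. Zero-freeness makes it exponentially small in $R$.
- The *statistical error* is $\sum_r w_r(f(t_r)-\hat f_r)$. As observed in [FH14], independent errors are amplified exponentially in $R$. Here $R=O(\log(n/\varepsilon))$ is enough, so the amplification is polynomial and an FPRAS at the nodes can absorb it.

Consequently, an FPRAS on any real interval of $U$, however short, extends to all of $U$. We obtain an FPRAS for each of the following problems, with $\rho$ fixed.

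| Quantity | Range | Best earlier bound known to us |
|---|---|---|
| Quantum XXZ ferromagnet, any graph | $\lvert\lambda\rvert\le\rho<1$, real or complex | quasi-polynomial [HMS20] |
| Ferromagnetic Ising model, any graph | complex $\lvert\lambda_v\rvert\le\rho<1$ | quasi-polynomial; polynomial for bounded degree [LSS19] |
| Matching polynomial, any graph | fixed non-real $\lambda$ | polynomial for bounded degree [PR17] or bounded connective constant [BGGS21] |
| $\operatorname{per}A$ and $\operatorname{haf}A$ | complex $\lvert a_{ij}-1\rvert\le\rho<1/2$ | quasi-polynomial [Bar17] |
| $\operatorname{per}(I+A)$ | complex, $\sum_j\lvert a_{ij}\rvert\le\rho<1$ | quasi-polynomial [Bar19] |

The first line needs the most work, since we know of no earlier FPRAS for it on any fixed interval. The algorithm of Bravyi and Gosset [BG17] covers XY and transverse-field ferromagnets, but not the Heisenberg interaction.

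The analytic ingredients are classical. For the stability of extrapolation, see [DT19, Tre20]. Logarithmically many Richardson nodes are used in Hamiltonian simulation [LKW19]. Continuation from parameters without a sign problem is an established heuristic in lattice gauge theory [dFP02]. Our contributions are the resulting polynomial-time reduction, its consequences, and the mixing theorem for quantum ferromagnets.

Section 2 develops the extrapolation method. Section 3 treats quantum ferromagnets, and Section 4 the other applications. Three auxiliary lemmas are proved in Section 5.

## 2. Main results

We first bound the extrapolation error and the weights. We then turn these bounds into algorithms.

### 2.1. The extrapolation error

Given a segment $S=[a,b]\subset\mathbb C$ with $a\ne b$, a target $z$ and an integer $R\geq 1$, set
$$t_r=a+\frac rR(b-a),\qquad w_r=\prod_{s\ne r}\frac{z-t_s}{t_r-t_s},\qquad r=1,\dots,R. \tag{2.1}$$
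These weights solve the Vandermonde system
$$\sum_rw_r=1,\qquad \sum_rw_r(t_r-z)^p=0\quad(1\le p\le R-1).$$
They therefore cancel the terms of orders $1,\dots,R-1$ in the expansion of $f(t_r)-f(z)$.

**Proposition 2.1.** *Let $f$ be holomorphic near the closed disc with centre $c$ and radius $r_0$, and bounded there by $M$. Suppose that $S$ and $z$ lie in the open disc. Let $\Delta_+=\max_{t\in S}|z-t|$, and let $\Delta_-$ be the distance from $S$ to the boundary circle. Then*
$$\Big|f(z)-\sum_rw_rf(t_r)\Big|\le\frac{Mr_0}{r_0-|z-c|}\Big(\frac{\Delta_+}{\Delta_-}\Big)^{R},\qquad \sum_r|w_r|\le\Big(\frac{2e\Delta_+}{|b-a|}\Big)^{R-1}.$$

*Proof.* Put $\Phi(\zeta)=\prod_r(\zeta-t_r)$. The residue theorem gives Hermite's formula
$$f(z)-\sum_rw_rf(t_r)=\frac1{2\pi i}\oint_{|\zeta-c|=r_0}\frac{\Phi(z)}{\Phi(\zeta)}\,\frac{f(\zeta)}{\zeta-z}\,d\zeta,$$
and the first bound follows. Next,
$$|w_r|\le\frac{(R\Delta_+/|b-a|)^{R-1}}{(r-1)!\,(R-r)!}.$$
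Summing over $r$ and using $R^{R-1}/(R-1)!\le e^{R-1}$ gives the second bound. ∎

### 2.2. Multi-step Richardson-Romberg extrapolation for partition functions

When the zero-free region is a disc, one extrapolation is enough and the exponent is explicit.

**Proposition 2.2.** *Let $Z$ be a polynomial of degree at most $d\geq1$, with $Z(0)=1$ and no zero in the open unit disc. Let $f=\log Z$ with $f(0)=0$. Fix $\delta\in(0,1/8]$, $|z|\le1-4\delta$ and $\varepsilon\in(0,1)$. Use (2.1) with $S=[0,\delta]$ and*
$$R=\Big\lceil\frac1\delta\log\frac{8d}{\varepsilon\delta^2}\Big\rceil .$$
*If $|\hat f_r-f(t_r)|\le\eta:=\frac\varepsilon8\big(\frac\delta{2e}\big)^R$ for all $r$, then $|\sum_rw_r\hat f_r-f(z)|\le\varepsilon/4$. Moreover,*
$$1/\eta\le\big(d/(\varepsilon\delta)\big)^{O(\delta^{-1}\log(1/\delta))}.$$

*Proof.* Write $f(\zeta)=\sum_k\log(1-\zeta/z_k)$, where the roots satisfy $|z_k|\ge1$. On the disc of radius $r_0=1-\delta$ we have $|f|\le d\log(1/\delta)\le d/\delta$. Also $\Delta_+\le1-3\delta$ and $\Delta_-=1-2\delta$, so $\Delta_+/\Delta_-\le1-\delta$.

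By Proposition 2.1, the extrapolation error is at most $d(3\delta^2)^{-1}e^{-\delta R}\le\varepsilon/8$. The statistical error is at most $(2e/\delta)^R\eta=\varepsilon/8$. The bound on $1/\eta$ follows from the value of $R$. ∎

Now consider a class of instances $x$, each with a polynomial $Z_x$ of degree at most $d=\mathrm{poly}(|x|)$. Fix a connected open set $U\subset\mathbb C$ and a non-degenerate real interval $I\subset U$. We assume:

**(HZ)** No $Z_x$ has a zero in $U$.

**(HS)** Every $Z_x$ is positive on $I$, and there is an FPRAS for $Z_x(t)$, with $x$ and $t\in I\cap\mathbb Q$ as input.

**Theorem 2.1.** *Assume* **(HZ)** *and* **(HS)**. *For every compact set $\mathcal K\subset U$, there is an FPRAS for $Z_x(z)$, with $x$ and $z\in\mathcal K\cap\mathbb Q[i]$ as input. It estimates $Z_x$ at only $O(\log(2d/\varepsilon))$ points of $I$. It is deterministic if the algorithm in* **(HS)** *is.*

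*Proof.* Call an open disc $D(c,\rho)$ with rational centre and radius *admissible* if $D(c,6\rho)\subset U$. Finitely many admissible discs cover $\mathcal K$, so we may assume that $z$ lies in a fixed one.

Since $U$ is connected, there is a chain of admissible discs $D_j=D(c_j,\rho_j)$, $0\le j\le k$, such that $D_0$ is centred at an interior point of $I$, consecutive discs intersect, and $z\in D_k$. Choose non-degenerate segments with rational endpoints
$$S_0\subset I\cap D_0,\qquad S_j\subset D_{j-1}\cap D_j\quad(1\le j\le k).$$
These choices do not depend on $x$ or $\varepsilon$.

Let $f_j$ be a branch of $\log Z_x$ on $D(c_j,6\rho_j)$. Choose the branches so that $f_0$ is real on $S_0$ and $f_j=f_{j-1}$ on $D_{j-1}\cap D_j$. The closed disc of radius $5\rho_j$ around $c_j$ is at distance at least $\rho_j$ from every root. On this disc we therefore have $|f_j'|\le d/\rho_j$ and $|f_j-f_j(c_j)|\le5d$.

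The weights sum to one, so we may apply Proposition 2.1 to $f_j-f_j(c_j)$. For any target in $D_j$ we have $\Delta_+\le2\rho_j$ and $\Delta_-\ge4\rho_j$. Thus $R$ nodes on $S_j$ give extrapolation error at most $7d\,2^{-R}$, and
$$\sum_r|w_r|\le A^R,\qquad A=\max_j\frac{4e\rho_j}{|S_j|}.$$

Set $\eta_{k+1}=\varepsilon/4$ and, for $j=k,\dots,0$,
$$R_j=\lceil\log_2(14d/\eta_{j+1})\rceil,\qquad\eta_j=\frac{\eta_{j+1}}{2A^{R_j}}.$$
Suppose that $f_j$ is known within $\eta_j$ at the $R_j$ nodes of $S_j$. Then extrapolation gives $f_j$ within $\eta_{j+1}$ at any point of $D_j$. For $j<k$, this gives $f_{j+1}$ at the nodes of $S_{j+1}$. For $j=k$, it gives $f_k(z)$ within $\varepsilon/4$.

The recursion satisfies
$$d/\eta_j\le2A\,(14d/\eta_{j+1})^{1+\log_2A}.$$
Since $k$ and $A$ are constants, $1/\eta_0$ is polynomial in $d/\varepsilon$, and $R_0=O(\log(2d/\varepsilon))$.

At each node of $S_0$, run the algorithm of **(HS)** with tolerance $\eta_0/4$ and take the median of $O(\log R_0)$ runs. Then compute its logarithm within $\eta_0/2$. With probability at least $3/4$, all these values are within $\eta_0$ of the corresponding values of $f_0$.

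The weights lie in $\mathbb Q[i]$ and have polynomial bit length, so the $k+1$ extrapolations can be performed exactly. Finally, $|f_k(z)-f_0(t)|=O(d)$ for $t\in S_0$. The result can therefore be exponentiated to relative accuracy $\varepsilon/4$ in polynomial time. ∎

The next corollary allows every variable to carry its own complex phase.

**Corollary 2.1.** *Let $P_x(u_1,\dots,u_k)$ have non-negative coefficients and polynomially bounded degree, and fix $\eta\in(0,1)$. Consider the inputs $(x,z)$, $z\in\mathbb Q[i]^k$, for which $P_x$ has no zero in*
$$\mathcal D(z)=\{u:\ |u_j|\le(1+\eta)|z_j|\text{ for all }j\}.$$
*Suppose that $P_x(u)$ has an FPRAS at the non-negative rational points $u\in\mathcal D(z)$ with the same support as $z$. Then $P_x(z)$ has an FPRAS.*

*Proof.* Write $z_j=a_j+ib_j$. Compute rationals $m_j$ with $|z_j|\le m_j\le(1+\eta/3)|z_j|$, and put
$$\psi_j(\zeta)=m_j+b_j\zeta+(m_j-a_j)\zeta^2.$$
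Then $\psi_j(i)=z_j$. For $y\in[0,1]$, the inequality $b_j^2\le m_j^2-a_j^2$ gives
$$|\psi_j(iy)|^2\le m_j^2-y^2(1-y^2)(m_j-a_j)^2\le m_j^2.$$
Also $|\psi_j'(\zeta)|\le9m_j$ for $|\zeta|\le2$. On the open $(\eta/27)$-neighbourhood $U$ of the segment $[0,i]$, it follows that
$$|\psi_j|\le(1+\eta/3)^2|z_j|\le(1+\eta)|z_j|.$$
Hence the polynomial $\zeta\mapsto P_x(\psi(\zeta))$ satisfies **(HZ)**. For $t\in I=[0,\eta/30]$ we have $\psi_j(t)\ge m_j(1-t)$, which gives **(HS)**. Apply Theorem 2.1 at $\zeta=i$. ∎

### 2.3. Comparison with Taylor interpolation

Taylor interpolation is the limit of (2.1) in which the nodes coalesce. It then needs derivatives of order $R$, whose enumeration costs $n^{O(R)}$. With the nodes spread over an interval of fixed length, the cost of order $R$ is $e^{O(R)}\mathrm{poly}(n)$.

**Remark 2.1 (The exponent).** Any method that uses only approximate values on an interval must lose a power of $\varepsilon$, and this power must grow near the boundary of $U$. Indeed, $1$ and $1+\zeta^k$ are both zero-free in the unit disc. They differ by at most $8^{-k}$ on $[0,1/8]$, and by $z^k$ at $z\in(1/8,1)$. Taking $z^k$ just above $3\varepsilon$ forces a tolerance of order at most $\varepsilon^{\log8/\log(1/z)}$. In this black-box sense, the exponent of $1/\varepsilon$ in Proposition 2.2 is optimal up to a factor $O(\log(1/\delta))$.

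## 3. Application: quantum ferromagnets on arbitrary graphs

### 3.1. Notations and hypotheses

Consider $n\ge2$ qubits with computational basis indexed by $\{0,1\}^n$. Let $S_{ij}$ swap qubits $i$ and $j$, and let $\Pi_{ij}$ project on the basis states in which they are equal. Let $N$ count the ones. Given rationals $J_{ij},K_{ij}\ge0$, which absorb the inverse temperature, set
$$H=\sum_{i<j}\big[J_{ij}(I-S_{ij})+K_{ij}(I-\Pi_{ij})\big],\qquad\Lambda=1+\sum_{i<j}(J_{ij}+K_{ij}).$$
Up to an additive constant,
$$H=-\frac12\sum_{i<j}\big[J_{ij}(\sigma^x_i\sigma^x_j+\sigma^y_i\sigma^y_j)+(J_{ij}+K_{ij})\sigma^z_i\sigma^z_j\big].$$
This is the XXZ ferromagnet. The isotropic Heisenberg ferromagnet is the case $K=0$.

The operators $H$ and $N$ commute. The function
$$Z(\lambda)=\operatorname{tr}(\lambda^Ne^{-H})$$
is a polynomial of degree $n$ with $Z(0)=1$. The partition function in a field $h$ is $\operatorname{tr}\exp(-H+h\sum_i\sigma_i^z)=e^{hn}Z(e^{-2h})$.

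We use the quantum Lee-Yang theorem of Asano and Suzuki-Fisher [Asa70, SF71]. For two-body spin-½ couplings with $J^z_{ij}\ge|J^x_{ij}|,|J^y_{ij}|$, it states that the partition function does not vanish when $\operatorname{Re}h\ne0$. In particular,
$$Z(\lambda)\ne0\qquad\text{for }|\lambda|<1. \tag{3.1}$$

**Theorem 3.1.** *Let $\delta\in(0,1/8]$ be rational and $|\lambda|\le1-4\delta$. A classical randomized algorithm computes $Z(\lambda)$ within relative error $\varepsilon$, with probability at least $3/4$, in time*
$$\mathrm{poly}(\text{input size},\Lambda)\cdot\big(n/(\varepsilon\delta)\big)^{O(\delta^{-1}\log(1/\delta))}.$$

For fixed $\delta$, the degree of this polynomial bound depends neither on the graph nor on the temperature. The symmetry $Z(\lambda)=\lambda^nZ(1/\lambda)$ covers $|\lambda|>1$ as well. We do not settle the zero-field case $\lambda=1$. Nor do we treat negative couplings in the $xy$-plane, which [HMS20] allows.

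It remains to construct an FPRAS on $(0,1/8]$.

### 3.2. A variance bound for clusters

We use the graphical representation of [Tot93, AN94]. Fix pairs $\{i_s,j_s\}$ and independent random variables
$$\omega_s\in\{\mathrm{id},\mathrm{swap},\mathrm{glue}\},\qquad s=1,\dots,m.$$
Let $A_s$ be $I$, $S_{i_sj_s}$ or $\Pi_{i_sj_s}$ according to $\omega_s$. Put
$$\tilde Z(t)=\mathbb E\operatorname{tr}(t^NA_m\cdots A_1). \tag{3.2}$$
By Lemma 5.1, it is enough to approximate quantities of this form.

Consider the sites $(i,s)$ with $1\le i\le n$ and $0\le s\le m$, and identify $(i,m)$ with $(i,0)$. At step $s$, link every $(i,s-1)$ to $(i,s)$, except that the two links of the pair $\{i_s,j_s\}$ cross when $\omega_s=\mathrm{swap}$. Following these links from $(a,0)$ to level $m$ defines the *strand* $a$. When $\omega_s=\mathrm{glue}$, add a link between $(i_s,s-1)$ and $(j_s,s-1)$.

A *cluster* is a connected component of the resulting graph. Step $s$ *touches* a cluster if the cluster contains $(i_s,s-1)$ or $(j_s,s-1)$. We always record a cluster $\gamma$ together with the outcomes of the steps that touch it. Let $|\gamma|\ge1$ be its number of strands, and let $\mathcal C$ be the random set of clusters.

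If step $s$ does not touch a cluster, none of the four sites of that step belongs to it. Changing $\omega_s$ then leaves the cluster intact. Therefore:

**(C)** The event $\{\gamma\in\mathcal C\}$ is exactly the event that the steps touching $\gamma$ have their recorded outcomes.

The trace in (3.2) sums over the $\{0,1\}$-colourings of the sites that are constant on clusters. Hence
$$\tilde Z(t)=\mathbb E\prod_{\gamma\in\mathcal C}(1+t^{|\gamma|})=\sum_Tt^{|T|}\,\mathbb P(T\subset\mathcal C),\qquad|T|:=\sum_{\gamma\in T}|\gamma|\le n. \tag{3.3}$$

The following bound is the key estimate. Its constant does not depend on $m$, although a cluster may interact with arbitrarily many others.

**Proposition 3.1.** *For any independent $\omega_1,\dots,\omega_m$ and any real function $g$ on clusters,*
$$\operatorname{Var}\Big(\sum_{\gamma\in\mathcal C}g(\gamma)\Big)\le3\,\mathbb E\sum_{\gamma\in\mathcal C}|\gamma|^2g(\gamma)^2.$$

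*Proof.* Let $F=\sum_{\gamma\in\mathcal C}g(\gamma)$. Put $\mathcal F_s=\sigma(\omega_1,\dots,\omega_s)$ and
$$D_s=\mathbb E[\,\cdot\mid\mathcal F_s]-\mathbb E[\,\cdot\mid\mathcal F_{s-1}].$$
For a set $B$ of one or two strands, let $Y_B=g(\gamma)$ if some $\gamma\in\mathcal C$ contains all the strands of $B$, and let $Y_B=0$ otherwise.

Fix $s$, and let $a\ne b$ be the strands passing through $(i_s,s-1)$ and $(j_s,s-1)$. They are $\mathcal F_{s-1}$-measurable. The clusters touched by step $s$ contribute
$$Y_{\{a\}}+Y_{\{b\}}-Y_{\{a,b\}}$$
to $F$. By **(C)**, the contribution of the other clusters does not depend on $\omega_s$, so $D_s$ annihilates it.

For each possible value of $(a,b)$, on the $\mathcal F_{s-1}$-measurable event that this value occurs, we thus have
$$D_sF=D_sY_{\{a\}}+D_sY_{\{b\}}-D_sY_{\{a,b\}}.$$
It follows that $(D_sF)^2\le3\sum_B(D_sY_B)^2$, where the sum runs over all sets of one or two strands. By orthogonality of martingale increments,
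$$\operatorname{Var}F\le3\sum_B\operatorname{Var}Y_B\le3\,\mathbb E\sum_BY_B^2=3\,\mathbb E\sum_{\gamma\in\mathcal C}\frac{|\gamma|(|\gamma|+1)}2\,g(\gamma)^2.$$
Finally, $|\gamma|(|\gamma|+1)/2\le|\gamma|^2$. ∎

### 3.3. Rapid mixing at small fugacity

Let $\Omega$ be the family of sets $T$ of clusters with $\mathbb P(T\subset\mathcal C)>0$. It is closed under taking subsets. By (3.3),
$$\pi_t(T)=t^{|T|}\,\mathbb P(T\subset\mathcal C)/\tilde Z(t)$$
is a probability measure on $\Omega$. Write $\mathbb P_T=\mathbb P(\,\cdot\mid T\subset\mathcal C)$. By **(C)**, this conditioning fixes some of the $\omega_s$ and leaves the others independent. In particular, $\mathbb P_T$ is easy to sample, and Proposition 3.1 applies to it.

Let $\mathcal L$ generate the continuous-time chain in which each $\gamma\in T$ is deleted at rate $1$, and each $\gamma\notin T$ is added at rate
$$r(T,\gamma)=t^{|\gamma|}\,\mathbb P_T(\gamma\in\mathcal C)=\frac{\pi_t(T\cup\{\gamma\})}{\pi_t(T)}.$$
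This chain is irreducible and reversible for $\pi_t$. It resembles the polymer dynamics of [CGG+21], but here the clusters also interact through shared steps.

**Proposition 3.2.** *For $0<t\le1/8$, the spectral gap of $\mathcal L$ is at least $5/8$.*

*Proof.* We use Lemma 5.2 and its notation. Fix $\varphi:\Omega\to\mathbb R$ and $T\in\Omega$. Put
$$g(\gamma)=t^{|\gamma|}u(T,\gamma),\qquad F=\sum_{\gamma\in\mathcal C}g(\gamma),$$
and note that $g$ vanishes on $T$. For distinct $\gamma,\gamma'\notin T$,
$$r(T;\gamma,\gamma')=t^{|\gamma|+|\gamma'|}\,\mathbb P_T(\gamma,\gamma'\in\mathcal C).$$
Consequently,
$$Q(T)=(\mathbb E_TF)^2-\mathbb E_TF^2+\mathbb E_T\sum_{\gamma\in\mathcal C}g(\gamma)^2\ge-\operatorname{Var}_TF.$$
Proposition 3.1 and the inequality $k^2t^k\le1/8$ for $k\ge1$ give
$$Q(T)\ge-3\sum_\gamma|\gamma|^2t^{|\gamma|}\,r(T,\gamma)u(T,\gamma)^2\ge-\frac38\sum_\gamma r(T,\gamma)u(T,\gamma)^2.$$
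Lemma 5.2 now yields $\pi_t[(\mathcal L\varphi)^2]\ge\frac58\mathcal E(\varphi)$. Applied to an eigenfunction of $-\mathcal L$ with eigenvalue $\mu>0$, this reads $\mu^2\ge\frac58\mu$. ∎

**Proposition 3.3.** *For rational $t\in(0,1/8]$, $Z(t)$ can be computed within relative error $\varepsilon$, with probability at least $3/4$, in time polynomial in the input size, $\Lambda$ and $1/\varepsilon$.*

*Proof.* Take $\tilde Z$ from Lemma 5.1, and consider the following discrete-time chain on $\Omega$. With probability $1/2$, do nothing. Otherwise:

1. Choose a strand uniformly at random and draw $\omega$ from $\mathbb P_T$. Let $\gamma$ be the cluster of that strand.
2. If $\gamma\in T$, delete it with probability $1/|\gamma|$.
3. If $\gamma\notin T$, add it with probability $t^{|\gamma|}/|\gamma|$.

One step takes polynomial time, and the transition matrix is $I+\mathcal L/(2n)$. The chain is lazy, and its gap is at least $1/(4n)$ by Proposition 3.2.

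By (3.3), $1\le\tilde Z(t)\le(1+t)^n$, so $\pi_t(\emptyset)\ge2^{-n}$. After $\ell$ steps from $\emptyset$, the total variation distance to $\pi_t$ is therefore at most $2^{n/2}e^{-\ell/(4n)}$.

Let $t_j=t(1-1/n)^j$ and $k=\lceil n\log(8n/\varepsilon)\rceil$. Then $1\le\tilde Z(t_k)\le e^{\varepsilon/8}$, and
$$\frac{\tilde Z(t_{j+1})}{\tilde Z(t_j)}=\pi_{t_j}\big[(1-1/n)^{|T|}\big].$$
The integrand lies in $[1/4,1]$. Lemma 5.3 estimates the product of these $k$ ratios within relative error $\varepsilon/16$. The reciprocal of this estimate approximates $Z(t)$ within relative error $\varepsilon$. ∎

*Proof of Theorem 3.1.* By (3.1), Proposition 2.2 applies with $d=n$. Its nodes lie in $(0,1/8]$, where $\log Z$ is the real logarithm. At each node, apply Proposition 3.3 with tolerance $\eta/4$, take the median of $O(\log R)$ runs, and compute the logarithm within $\eta/2$.

With probability at least $3/4$, the sum $\sum_rw_r\hat f_r$ is within $\varepsilon/4$ of $\log Z(\lambda)$. We output its exponential, computed to relative accuracy $\varepsilon/4$. The running time follows from the bound on $1/\eta$. ∎

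## 4. Further illustrations

In this section all inputs are rational, and $\rho$ is a fixed constant.

**Theorem 4.1.** *Each of the following quantities has an FPRAS.*

1. *The ferromagnetic Ising partition function*
$$\sum_{S\subset V}\ \prod_{e\in\partial S}b_e\prod_{v\in S}\lambda_v$$
*of an arbitrary graph, where $\partial S$ is the edge boundary of $S$, $0<b_e\le1$, and the $\lambda_v$ are complex with $0<|\lambda_v|\le\rho<1$.*
2. *The matching polynomial $\sum_M\lambda^{|M|}$ of an arbitrary graph, for any fixed $\lambda\in\mathbb Q[i]\setminus(-\infty,0]$.*
3. *$\operatorname{per}(I+A)$, for complex matrices with $\sum_j|a_{ij}|\le\rho<1$ for every $i$.*
4. *$\operatorname{per}A$, for complex matrices with $|a_{ij}-1|\le\rho<1/2$, and $\operatorname{haf}A$, for symmetric such matrices of even order.*

*Proof.* (1) By the Lee-Yang theorem [LY52], the polynomial does not vanish when all $|\lambda_v|<1$. For real $\lambda_v\in(0,1)$, add a new vertex joined to each $v$ by an edge of weight $\lambda_v$. The zero-field partition function of the new graph is twice the original one. It has an FPRAS for arbitrary ferromagnetic couplings [JS93]. Apply Corollary 2.1 with $(1+\eta)\rho<1$.

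(2) All zeros of the matching polynomial are real and negative [HL72]. For positive edge weights, the weighted sum over matchings has an FPRAS whose running time is also polynomial in the largest weight [JS89]. Apply Theorem 2.1 with $U=\mathbb C\setminus(-\infty,0]$ and $I=[1/2,1]$.

(3) We have $\operatorname{per}(I+A)\ne0$ whenever every row sum $\sum_j|a_{ij}|$ is less than $1$ [Bar19]. Permanents of non-negative matrices have an FPRAS [JSV04]. Apply Corollary 2.1 to the entries of $A$, with $(1+\eta)\rho<1$.

(4) Neither the permanent nor the hafnian vanishes when all entries are within $1/2$ of $1$ [Bar17]. Consider
$$A(\zeta)=\operatorname{Re}A+\zeta\operatorname{Im}A$$
on the $(1/2-\rho)$-neighbourhood $U$ of $[0,i]$. Its entries stay within $1/2$ of $1$, which gives **(HZ)**. For real $\zeta\in U$, they lie in $[1/2,3/2]$. For the permanent, **(HS)** then follows from [JSV04].

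For a real symmetric matrix of order $2n$ with entries in $[1/2,3/2]$, let $m_k$ be the total weight of the matchings with $k$ edges. Every matching extends to a perfect matching, so $m_{n-j}\le2^j\binom njm_n$. Therefore
$$m_n\le s^{-n}\sum_km_ks^k\le(1+2/s)^nm_n.$$
Taking $s=\lceil8n/\varepsilon\rceil$ and using [JS89] gives **(HS)** for the hafnian $m_n$. In both cases, apply Theorem 2.1 at $\zeta=i$. ∎

**Remark 4.1.** The first two ranges are essentially maximal. For a uniform rational edge weight $b\in(0,1)$, approximating the Ising partition function is #P-hard at every non-real $\lambda\in\mathbb Q[i]$ on the unit circle [BGPR22]. Approximating the matching polynomial of general graphs is #P-hard at every negative rational $\lambda$ [BGGS21].

Our last result replaces the bounded-degree hypothesis of [PR17] by a bound on the total interaction at each site.

**Theorem 4.2.** *Let $U$ be a connected open set containing $0$. Consider the spin systems*
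$$Z(z)=\sum_{\sigma\in\{1,\dots,q\}^n}\ \prod_e\big(1+z\phi_e(\sigma_e)\big),$$
*where the $e$ are non-empty sets of sites and the $\phi_e$ are real tables satisfying $\sum_{e\ni v}|e|\,\|\phi_e\|_\infty\le1$ for every site $v$. On the class of such systems with no zero in $U$, there is an FPRAS on each compact subset of $U$.*

*Proof.* Let $0\le t\le1/8$. Changing the spin at $u$ changes the unnormalized conditional log-weights at $v\neq u$ by at most
$$s_{uv}=\frac27\sum_{e\ni u,v}\|\phi_e\|_\infty.$$
It thus changes the conditional law at $v$ by at most $2s_{uv}$ in total variation. Since $\sum_v2s_{uv}\le4/7$, path coupling [BD97] shows that Glauber dynamics mixes in $O(n\log n)$ steps.

Between the parameters $jt/n$ and $(j+1)t/n$, the logarithm of each configuration weight changes by at most $1/7$. Since $Z(0)=q^n$, Lemma 5.3 gives **(HS)** on $[0,1/8]$. Apply Theorem 2.1 to a subinterval contained in $U$. ∎

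## 5. Technical results

The first lemma is a standard product formula, used in a similar form in [BG17].

**Lemma 5.1.** *Given $H$ and $\varepsilon\in(0,1)$, one can construct an expression (3.2) with rational probabilities and $m=O(n^2\Lambda^2/\varepsilon)$ such that $|\log\tilde Z(t)-\log Z(t)|\le\varepsilon/4$ for all $t>0$.*

*Proof.* Let $L=\lceil48\Lambda^2/\varepsilon\rceil$ and $x=2\Lambda/L\le1/4$. For each pair, set
$$G_{ij}=\Big(1-\frac{J_{ij}+K_{ij}}{2L}\Big)I+\frac{J_{ij}}{2L}S_{ij}+\frac{K_{ij}}{2L}\Pi_{ij}.$$
Let $V$ be the product of the $G_{ij}$ in a fixed order. Each factor is symmetric and is a convex combination of $I$, $S_{ij}$ and $\Pi_{ij}$. Hence $\tilde Z(t)=\operatorname{tr}(t^N(V^*V)^L)$ has the form (3.2).

Expanding the product gives
$$\|V^*V-I+H/L\|\le e^x-1-x\le x^2,\qquad\|V^*V-I\|\le5x/4.$$
Since $|\log(1+y)-y|\le y^2$ for $|y|\le1/2$, the Hermitian operator $H'=-L\log(V^*V)$ satisfies
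$$\|H'-H\|\le3Lx^2\le\varepsilon/4.$$
Both $H$ and $H'$ commute with $N$. On each eigenspace of $N$, Weyl's inequality shows that the traces of $e^{-H}$ and $e^{-H'}$ agree within a factor $e^{\varepsilon/4}$. Summing with the weights $t^k$ concludes the proof. ∎

The next lemma is the Bochner-type inequality of [BCDP06]. We prove the form that we need.

Let $\pi$ be a positive probability measure on a finite family $\Omega$ of finite sets, closed under taking subsets. Write $T+\gamma$ for $T\cup\{\gamma\}$ and $T-\gamma$ for $T\setminus\{\gamma\}$. Given $\varphi:\Omega\to\mathbb R$, define
$$u(T,\gamma)=\varphi(T+\gamma)-\varphi(T),\qquad r(T,\gamma)=\frac{\pi(T+\gamma)}{\pi(T)},\qquad r(T;\gamma,\gamma')=\frac{\pi(T+\gamma+\gamma')}{\pi(T)}.$$
Each quantity is set to zero unless the added elements are distinct, lie outside $T$, and produce a member of $\Omega$. Let $\mathcal L$ have birth rates $r(T,\gamma)$ and death rates $1$. Its Dirichlet form is
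$$\mathcal E(\varphi)=\pi\Big[\sum_\gamma r(T,\gamma)u(T,\gamma)^2\Big].$$

**Lemma 5.2.** *One has $\pi[(\mathcal L\varphi)^2]\ge\mathcal E(\varphi)+\pi[Q]$, where*
$$Q(T)=\Big(\sum_\gamma r(T,\gamma)u(T,\gamma)\Big)^2-\sum_{\gamma\ne\gamma'}r(T;\gamma,\gamma')\,u(T,\gamma)\,u(T,\gamma').$$

*Proof.* Write $\mathcal L\varphi=B-A$, with
$$A(T)=\sum_{\gamma\in T}u(T-\gamma,\gamma),\qquad B(T)=\sum_\gamma r(T,\gamma)u(T,\gamma).$$
For every function $\Psi$,
$$\pi\Big[\sum_{\gamma\in T}\Psi(T-\gamma,\gamma)\Big]=\pi\Big[\sum_\gamma r(T,\gamma)\Psi(T,\gamma)\Big].$$
Abbreviate $u=u(T,\gamma)$, $u'=u(T,\gamma')$ and $r_2=r(T;\gamma,\gamma')$. When $r_2>0$, set
$$\Delta=u(T+\gamma',\gamma)-u=u(T+\gamma,\gamma')-u'.$$
Applying the preceding identity, and symmetrizing in $\gamma,\gamma'$ for the cross term, gives
$$\pi[A^2]=\mathcal E(\varphi)+\pi\Big[\sum_{\gamma\ne\gamma'}r_2(u+\Delta)(u'+\Delta)\Big],$$
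$$2\pi[AB]=\pi\Big[\sum_{\gamma\ne\gamma'}r_2\big(u(u'+\Delta)+u'(u+\Delta)\big)\Big].$$
Hence
$$\pi[(B-A)^2]=\mathcal E(\varphi)+\pi[Q]+\pi\Big[\sum_{\gamma\ne\gamma'}r_2\Delta^2\Big],$$
and the last term is non-negative. ∎

The last lemma is the usual reduction from counting to sampling, as in [JS89].

**Lemma 5.3.** *Suppose that each of the probability measures $\mu_1,\dots,\mu_k$ can be sampled within total variation $\xi$ in time polynomial in the input size and $\log(1/\xi)$. Let $\phi_1,\dots,\phi_k$ be polynomial-time computable functions with values in $[1/4,4]$. Then $\prod_j\mu_j[\phi_j]$ can be estimated within relative error $\varepsilon$, with probability at least $3/4$, in time polynomial in the input size, $k$ and $1/\varepsilon$.*

*Proof.* Use $M=O(k^2\varepsilon^{-2}\log(16k))$ samples for each factor. For exact samples, Hoeffding's inequality shows that all the empirical means have relative error at most $\varepsilon/(2k)$, with probability at least $7/8$. Their product then has relative error at most $\varepsilon$. With $\xi=1/(8kM)$, the approximate samples can be coupled to exact ones with probability at least $7/8$. ∎
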